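\documentclass[oneside]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[Edges of rotation sets]{Edges of rotation sets\\ of torus homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an edge of the rotation set of a torus homeomorphism contains a rational point whenever the line through it has rational slope or meets $\Q^2$. This extends the rational case of the Franks--Misiurewicz conjecture from segments to all rotation sets, and it yields smooth convex bodies no translate of which is a rotation set. The condition on the line cannot be dropped: we construct a rotation set with nonempty interior having an edge without rational points. The proofs of these two theorems rely only on classical results.
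\end{abstract}

\maketitle

Let $F\colon\R^2\to\R^2$ be a lift of a homeomorphism $f$ of $\T^2$ homotopic to the identity. Its \emph{rotation set} $\rho(F)$, which consists of all limits of $(F^{n_i}(z_i)-z_i)/n_i$ with $n_i\to\infty$, is compact and convex \cite{mz}. An \emph{edge} of a compact convex set is an intersection with a supporting line which is not a single point. We call a line \emph{resonant} if it has rational slope (possibly vertical) or contains a point of $\Q^2$. This note is devoted to the following theorem.

\begin{theorem}\label{th:edge}
Every edge of $\rho(F)$ which lies on a resonant line contains a rational point.
\end{theorem}

Le Calvez and Tal \cite{lt} showed that the boundary of $\rho(F)$ contains no segment of irrational slope with a rational point in its interior. The two statements together give:

\begin{corollary}\label{co:fm}
An edge of $\rho(F)$ on a resonant line either has rational slope and contains rational points, or has irrational slope and a rational endpoint.
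\end{corollary}

We also obtain an obstruction which does not depend on the position of the set, and which applies to many convex bodies with $C^\infty$ boundary.

\begin{corollary}
If a compact convex set has two vertical edges at irrational distance from each other, then none of its translates is a rotation set.
\end{corollary}
\begin{proof}
In any translate, one of the two edges has irrational abscissa.
\end{proof}

Franks and Misiurewicz \cite{fm} conjectured that the alternative of Corollary \ref{co:fm} holds whenever $\rho(F)$ is itself a segment. Avila found a counterexample on a non-resonant line (unpublished, see \cite{kps}). For segments of rational slope, the conjecture was proved for extensions of irrational rotations in \cite{kps}, under a bounded deviations hypothesis in \cite{ps}, and very recently in general \cite{rational, normal}. These results concern rotation sets contained in a line. Theorem \ref{th:edge} includes them, and its new content is the case of nonempty interior. In that case $f$ has periodic points, so the irrational circle factor used in \cite{kps, ps} does not exist. Every polygon with rational vertices is a rotation set \cite{kw-polygon}, and as far as we know the only published restriction on the edges of a two-dimensional rotation set is the one from \cite{lt}.

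One could expect that, when the interior is nonempty, all edges contain rational points. Our second result, proved in \S\ref{sec:example}, shows that this is false. We do not determine which non-resonant lines can carry an edge.

\begin{theorem}\label{th:example}
There exists $F$ such that $\rho(F)$ has nonempty interior and has an edge containing no rational point.
\end{theorem}

Theorem \ref{th:edge} will be deduced from a statement which does not mention supporting lines. Let $\A=\R\times\T$, and let $\hat\A=\A\cup\{-\infty,+\infty\}$ be the sphere obtained by adding the two ends, with $\pr_1(\pm\infty)=\pm\infty$. We keep the name $F$ for the induced homeomorphism of $\hat\A$. A \emph{trailing continuum} of speed $\alpha$ is a continuum $K\subset\hat\A$, containing $-\infty$ and at least one other point, such that
\[
\pr_1F^n(z)\le n\alpha\qquad\text{for all } z\in K \text{ and } n\in\Z.
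\]
The rotation vector of an $f$-invariant probability $\mu$ is $\int(F-\id)\,d\mu$.

\begin{theorem}\label{th:key}
If $\alpha$ is irrational and $F$ has a trailing continuum of speed $\alpha$, then all ergodic measures whose rotation vector has first coordinate $\alpha$ have the same rotation vector.
\end{theorem}

The method comes from the triple boundary lemma of Koropecki, Le Calvez and Tal \cite{klt}. There, a small disk meeting an invariant domain is represented by a maximal cross-cut. This choice can be made compatibly with the dynamics unless there is trapping, and trapping produces wandering points. Planarity then constrains the order of the cross-cuts, and on the torus the integer translates supply the disjoint copies that are needed. Here no domain is invariant, so we use a monotone family of domains permuted by $F$ and maximize over the family: we look at the first parameter at which the boundary reaches a given disk. The analogue of trapping is that the whole disk is absorbed at that parameter, and this again forces it to wander.

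The family itself consists of the stable sets at infinity of Kocsard and Pereira-Rodrigues \cite{kpr}, whose construction goes back to Birkhoff. Lemma \ref{lem:rot} adapts Herman's argument for the fibered rotation number \cite{herman}, and the way we follow an orbit along a boundary is related to the dragging lemma of \cite{kps}.

\subsection{Levels and cross-cuts}

Assume the hypotheses of Theorem \ref{th:key}. For $t\in\R$, let $K_t$ be the connected component containing $-\infty$ of the compact set
\[
E_t=\{z\in\hat\A:\pr_1F^n(z)\le t+n\alpha\text{ for all }n\in\Z\}.
\]
These continua increase with $t$ and satisfy
\[
F(K_t)=K_{t+\alpha},\qquad K_t+(1,0)=K_{t+1},\qquad K_t=\bigcap_{t'>t}K_{t'},
\]
the last identity because the intersection is a continuum in $E_t$. Since $K_0$ contains the trailing continuum, no $K_t$ is reduced to $-\infty$.

The complement of $K_t$ is connected. Indeed, suppose that $V$ is a complementary component not containing $+\infty$. Then $F^n(V)$ is such a component for $K_{t+n\alpha}$, so it misses $\{\pr_1>t+n\alpha\}$. Thus $K_t\cup V$ is a connected subset of $E_t$, which is absurd.

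Let $\Lambda_t\subset\R^2$ be the preimage of $K_t\cap\A$, and let $U_t=\R^2\setminus\Lambda_t$. The \emph{level} of $z\in\R^2$ is $m(z)=\inf\{t:z\in\Lambda_t\}\in\R\cup\{+\infty\}$. We have $\Lambda_t=\{m\le t\}$ and
\begin{equation}\label{eq:level}
m(F^n(z)+v)=m(z)+n\alpha+\pr_1v\qquad(n\in\Z,\ v\in\Z^2).
\end{equation}

The set $\hat\A\setminus K_t$ is an open disk containing $+\infty$. Its Riemann map lifts to a conformal map $\phi_t\colon U_t\to\{\pr_1>0\}$ which commutes with the translation by $(0,1)$, and $\phi_t(z)-z$ has a limit as $\pr_1z\to+\infty$. An \emph{end-cut} at level $t$ is a path $\gamma$, not necessarily simple, which starts at a point of $\Lambda_t$ and is otherwise contained in $U_t$. We use two classical facts about prime ends (see \cite[Chapter 2]{pom} and \cite{mather}). First, $\phi_t\circ\gamma$ converges at its initial time to a point $(0,\xi_t(\gamma))$. Second, a homeomorphism of the sphere sending one disk onto another extends to their prime end compactifications. Hence there are increasing homeomorphisms $h_{t,n}$ of $\R$, commuting with the unit translation, such that
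\[
\xi_{t+n\alpha}(F^n\circ\gamma)=h_{t,n}(\xi_t(\gamma)),\qquad h_{t,n+n'}=h_{t+n\alpha,n'}\circ h_{t,n}.
\]

Let $r_t$ be the horizontal half-line going right from a rightmost point of $\Lambda_t$. We normalize $\phi_t$ by a vertical translation so that $\xi_t(r_t)$ is the ordinate of $r_t$. We make these choices for $t\in[0,1)$ and extend them by horizontal translation. Then
\begin{equation}\label{eq:transl}
\xi_{t+j}(\gamma+(j,l))=\xi_t(\gamma)+l\quad\text{for }(j,l)\in\Z^2,\qquad h_{t+1,n}=h_{t,n}.
\end{equation}

A \emph{ray} is an end-cut defined on $[0,\infty)$ along which $\pr_1$ tends to $+\infty$ and $\pr_2$ tends to a finite limit, its \emph{height}. If two rays $\gamma,\gamma'$ at level $t$ are disjoint in $U_t$ and $\gamma$ has the smaller height, then $\xi_t(\gamma)\le\xi_t(\gamma')$, since otherwise their images under $\phi_t$ would cross.

\begin{lemma}\label{lem:cut}
The following hold for every $t\in\R$.
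\begin{enumerate}
\item If two end-cuts $\gamma,\gamma'$ at level $t$ have the same final point and their union has diameter less than $1$, then $|\xi_t(\gamma)-\xi_t(\gamma')|\le1$.
\item If a ray $\gamma$ at level $t$ lies in the strip $\{|\pr_2-y|\le R\}$, then $|\xi_t(\gamma)-y|\le R+1$.
\item Let $\gamma\colon[0,1]\to\R^2$ be an end-cut at level $t$, and let $\gamma^{t'}$ be its part starting at the last time it meets $\Lambda_{t'}$. If $t'>t$ is close enough to $t$, then $\gamma^{t'}$ is an end-cut at level $t'$ and $|\xi_{t'}(\gamma^{t'})-\xi_t(\gamma)|\le3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The two end-cuts form a cross-cut of $U_t$, possibly not simple, which is disjoint from its translate by $(0,1)$. If its ends $\xi\le\xi'$ satisfied $\xi+1<\xi'$, they would be interlaced with the ends $\xi+1,\xi'+1$ of the translate, and the two would meet.

(2) Compare $\gamma$ with the nearest vertical integer translates of $r_t$ lying strictly above and strictly below the strip.

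(3) Let $r$ be the vertical integer translate of $r_t$ with $1\le\xi_t(r)-\xi_t(\gamma)<2$. In the coordinate $\phi_t$, keep an initial piece of $\gamma$ of diameter less than $1/3$ and continue it horizontally to the right. This defines a ray $\beta$. Applied to $r$, the same operation gives a ray $\beta_1$ of larger height, disjoint from $\beta$ in $U_t$.

Since $\Lambda_{t'}$ decreases to $\Lambda_t$ and lies in $\{\pr_1\le t'\}$, for $t'$ close to $t$ it meets $\gamma,\beta,r,\beta_1$ only before the end of those initial pieces. Then $\gamma^{t'}$ and $\beta^{t'}$ begin with a common subpath, and so do $r^{t'}$ and $\beta_1^{t'}$. Using (2) for $r^{t'}$ we obtain
\[
\xi_{t'}(\gamma^{t'})=\xi_{t'}(\beta^{t'})\le\xi_{t'}(\beta_1^{t'})=\xi_{t'}(r^{t'})\le\xi_t(r)+1<\xi_t(\gamma)+3.
\]
The lower bound is symmetric.
\end{proof}

\begin{lemma}\label{lem:rot}
There is $\omega\in\R$ such that $(h_{t,n}(\xi)-\xi)/n\to\omega$ as $n\to+\infty$, uniformly in $t$ and $\xi$.
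\end{lemma}
\begin{proof}
The function $d_n(t)=h_{t,n}(0)$ is $1$-periodic, and $|h_{t,n}(\xi)-\xi-d_n(t)|\le1$ for every $\xi$. Therefore
\begin{equation}\label{eq:quasi}
|d_{n+n'}(t)-d_n(t)-d_{n'}(t+n\alpha)|\le1.
\end{equation}
Fix $n\geq 1$. Stop $F^n\circ r_t$ at a point of abscissa greater than $t+n\alpha$ and continue it horizontally. Lemma \ref{lem:cut}(2) applied to this ray gives $|d_n|\le\|F^n-\id\|_\infty+2$. Moreover, applying Lemma \ref{lem:cut}(3) to an end-cut and to its image under $F^n$, we see that $|d_n(t')-d_n(t)|\le8$ whenever $t'\ge t$ is close enough to $t$.

By Vitali's covering theorem, finitely many disjoint intervals $[t,t']$ on which this estimate holds cover $\T$ up to a set $E$ of measure less than $1/(1+\sup|d_n|)$. So there is a step function $s$ with
\[
|d_n-s|\le8+\sup|d_n|\cdot\mathbf 1_E,
\]
and the right hand side is a step function of integral less than $9$. Birkhoff averages of step functions under the irrational rotation by $n\alpha$ converge uniformly. Thus, for large $k$ and all $t$, the average $\frac1k\sum_{j<k}d_n(t+jn\alpha)$ is within $10$ of $c_n=\int s$. By \eqref{eq:quasi} and the boundedness of $d_0,\dots,d_{n-1}$, we get $|d_N(t)/N-c_n/n|\le12/n$ for all $t$ and all large $N$. As $n$ is arbitrary, the lemma follows.
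\end{proof}

\subsection{First contact with a disk}

Fix an ergodic measure $\mu$ with rotation vector $(\alpha,b)$, and let $M\subset\R^2$ be the preimage of its support. Null sets in $\R^2$ refer to the lift of $\mu$. For an open disk $B$ we write $m(B)=\inf_Bm$. The next lemma rules out trapping.

\begin{lemma}\label{lem:trap}
If an open disk $B$ meets $M$ and $m(B)<\infty$, then $B$ meets $U_{m(B)}$. Moreover, almost every $z$ of finite level satisfies $m(B)<m(z)$ for all open disks $B$ containing it.
\end{lemma}
\begin{proof}
By \eqref{eq:level} and the irrationality of $\alpha$, for each $c\in\R$ the Borel set $\{m=c\}$ projects to a subset of $\T^2$ disjoint from all its iterates, so it is null. In particular $B\cap\Lambda_{m(B)}$ is null. This gives the first claim, and the second follows by letting $B$ range over a countable basis.
\end{proof}

\begin{lemma}\label{lem:supp}
Either $\rho(F)$ lies in a non-vertical line, or $m(B)<\infty$ for every open disk $B$ meeting $M$.
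\end{lemma}
\begin{proof}
The interior of $\{m=\infty\}$ is invariant under $F$ and $\Z^2$. Suppose that one of its components $V$ meets $M$. The projection of $V$ has positive measure, so $F^q(V)=V+v$ for some $q\ge1$ and $v\in\Z^2$. Let $G$ be the stabilizer of $V$ in $\Z^2$. For almost every $z\in V$ there are $k_i\to\infty$ and $v_i\in\Z^2$ with $F^{qk_i}(z)-v_i\to z$ and $v_i/(qk_i)\to(\alpha,b)$. Then $v_i-k_iv\in G$ for large $i$, and since $\alpha$ is irrational we conclude that $G\ne\{0\}$.

For any nonzero $w\in G$, the set $V$ contains a curve $c$ obtained by concatenating the translates by $\Z w$ of a compact path. If $w$ were vertical, $c$ would project to an essential loop of $\A$, and such a loop meets $K_t$ for large $t$. Hence $G$ contains no nonzero vertical vector, so $G\subset\R w$ with $w$ non-vertical.

It follows that $V$ misses $c+u$ for all $u\in\Z^2\setminus\R w$, so $V$ lies in a strip $N$ parallel to $w$. Enlarge $N$ so that it contains $[0,1]^2$, and choose $u\in\Z^2$ such that $V+u$ and $V-u$ lie on opposite sides of $N$. The set $F^{qk}(N)-kv$ is connected, contains $V$ and misses $V\pm u$. Thus it stays between $c-u$ and $c+u$ for all $k$, and $\rho(F)\subset v/q+\R w$.
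\end{proof}

In the first alternative Theorem \ref{th:key} is obvious, so we assume the second.

\begin{lemma}\label{lem:far}
For each $\delta>0$ there is $C(\delta)$ with the following property. If $z\in M$, $\dist(z,\Lambda_t)\ge\delta$, and $\gamma$ is an end-cut at level $t$ of diameter less than $1$ ending at $z$, then $|\xi_t(\gamma)-\pr_2z|\le C(\delta)$.
\end{lemma}
\begin{proof}
By \eqref{eq:transl} we may assume $z\in[0,1]^2$. Cover $M\cap[0,1]^2$ by finitely many round open disks $B$ of diameter less than $\delta$, each meeting $M$. Each $m(B)$ is finite. By Lemma \ref{lem:trap} and the connectedness of $U_{m(B)}$, there is a path $\beta_B$ in $U_{m(B)}$ which starts in $B$ and ends with a horizontal half-line going right.

Let $B$ be one of these disks containing $z$. It misses $\Lambda_t$, so $t\le m(B)$ and $\beta_B\subset U_t$. Following $\gamma$, then a segment in $B$, and then $\beta_B$, we obtain a ray at level $t$. It lies in a horizontal strip which depends only on the finitely many $B$ and $\beta_B$, so Lemma \ref{lem:cut}(2) applies.
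\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{th:key}]
We show that $b=\omega$, which suffices because $\omega$ does not depend on $\mu$. Recall Atkinson's lemma \cite{atkinson}: if $\varphi$ is continuous with zero $\mu$-mean, then for almost every $x$ there are $k_i\to\infty$ with $f^{k_i}(x)\to x$ and $\sum_{k<k_i}\varphi(f^k(x))\to0$.

We can choose $z\in M$, with orbit $z_k=F^k(z)$, such that:
\begin{itemize}
\item[(a)] $(z_k-z)/k\to(\alpha,b)$ as $k\to\pm\infty$;
\item[(b)] $\dist(z,\Lambda_t)\to0$ as $t$ increases to $m(z)$;
\item[(c)] there are $k_i\to+\infty$ and $v_i\in\Z^2$ with $z_{k_i}-v_i\to z$ and $k_i\alpha-\pr_1v_i\to0$, and there are also such sequences with $k_i\to-\infty$.
\end{itemize}
Indeed, (a) is Birkhoff's theorem and (c) is Atkinson's lemma for $f$ and $f^{-1}$. Property (b) follows from Lemma \ref{lem:trap} if $m(z)$ is finite, and from Lemma \ref{lem:supp} otherwise.

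Let $\eta>0$. By Lemma \ref{lem:rot}, fix $n$ such that $|h_{t,n}(\xi)-\xi-n\omega|+1\le\eta n$ for all $t$ and $\xi$. Fix $0<\eps<1/2$ such that $F^n$ sends sets of diameter at most $\eps$ to sets of diameter less than $1/2$. For $t<m(z)$, put
\[
\delta_k=\dist(z_k,\Lambda_{t+k\alpha})>0.
\]
By uniform continuity, a positive lower bound for $\delta_k$ gives a positive lower bound for $\delta_{k'}$ when $|k-k'|\le n$, independently of $k$ and $t$.

For $t$ close to $m(z)$, let $J_t$ be the largest set of consecutive multiples of $n$ which contains $0$ and on which $\delta_k\le\eps$. By (b), the sets $J_t$ exhaust $n\Z$ as $t$ increases to $m(z)$. For $k\in J_t$, let $\gamma_k$ be the segment from a nearest point of $\Lambda_{t+k\alpha}$ to $z_k$, and put $x_k=\xi_{t+k\alpha}(\gamma_k)$. If $k,k+n\in J_t$, then Lemma \ref{lem:cut}(1) applies to $F^n\circ\gamma_k$ and $\gamma_{k+n}$, and gives $|x_{k+n}-x_k-n\omega|\le\eta n$. Summing and using Lemma \ref{lem:far}, we obtain
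\begin{equation}\label{eq:track}
|\pr_2(z_{k'}-z_k)-(k'-k)\omega|\le\eta(k'-k)+2C(\delta)
\end{equation}
whenever $k<k'$ belong to $J_t$ and $\delta_k,\delta_{k'}\ge\delta$.

Suppose first that every $J_t$ is finite, and let $k,k'$ be its extremities. Then $\delta_{k-n}$ and $\delta_{k'+n}$ exceed $\eps$, so \eqref{eq:track} holds with $\delta$ independent of $t$. As $t$ increases to $m(z)$ we have $k\to-\infty$ and $k'\to+\infty$, so (a) gives $|b-\omega|\le\eta$.

Suppose now that some $J_t$ is infinite, say unbounded above; the other case is symmetric. Fix $t'$ with $t<t'<m(z)$. By (c), $\liminf\delta_{k_i}\ge\dist(z,\Lambda_{t'})>0$. Hence \eqref{eq:track} holds for $k=0$ and for $k'$ a multiple of $n$ nearest to $k_i$, with $\delta$ independent of $i$. Again $|b-\omega|\le\eta$. Since $\eta$ is arbitrary, $b=\omega$.
\end{proof}

\begin{lemma}\label{lem:exist}
Every lift $F$ has a trailing continuum of speed $\alpha=\max\pr_1\rho(F)$.
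\end{lemma}
\begin{proof}
Let $D=\{\pr_1\le0\}\subset\hat\A$ and $c_k=\max\pr_1F^k(D)-k\alpha$ for $k\ge0$. The number $\max\pr_1F^k(D)$ is within $1$ of $\max\pr_1(F^k-\id)$. The latter is subadditive in $k$ and equal to $k\alpha+o(k)$, so it is at least $k\alpha$. Thus $-1\le c_k=o(k)$.

Given $i\ge1$, choose an integer $N>i$ with $(N-i)/i>1+\max_{k\le i}c_k$, and let $k_i\ge0$ maximize $c_k-|k-N|/i$. The maximum is at least $c_N\geq-1$, so $k_i>i$. By maximality, $c_{k_i+n}\le c_{k_i}+|n|/i$ for $|n|\le i$. Let $D_i$ be the horizontal integer translate of $F^{k_i}(D)$ with $\max\pr_1D_i\in(-1,0]$. Then $\max\pr_1F^n(D_i)\le n\alpha+|n|/i$ for $|n|\le i$, and any Hausdorff limit of a subsequence of $(D_i)$ is a trailing continuum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:edge}]
Assume for a contradiction that an edge $I$ on a resonant line $L$ has no rational point.

If $L$ has rational slope, it contains no rational point at all. After a change of coordinates in $\mathrm{GL}(2,\Z)$ we have $L=\{\pr_1=\alpha\}$, where $\alpha=\max\pr_1\rho(F)$ is irrational. The endpoints of $I$ are extreme points of $\rho(F)$, so they are rotation vectors of ergodic measures \cite{mz}. This contradicts Lemma \ref{lem:exist} and Theorem \ref{th:key}.

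Otherwise $L$ contains a rational point $p\notin\rho(F)$. We send $p$ to infinity by a projective change of coordinates. The idea is due to Kwapisz \cite{kw-apriori}; we give the argument in full. Let $(v,n)\in\Z^2\times\Z$ act on the plane by $z\mapsto F^n(z)-v$. For a compact set $Q\supset[0,1]^2$, let $R(Q)\subset\Z^3$ consist of the elements which send $Q$ to a set meeting $Q$. Then $R(Q)$ is at finite Hausdorff distance from $\{(F^n(z)-z,n):z\in\R^2,\ n\in\Z\}$. Hence the limits of sequences $s_ia_i$, with $a_i\in R(Q)$ and real $s_i\to0$, form the cone
\[
\mathcal C=\R\cdot(\rho(F)\times\{1\}).
\]
Since this holds for all large $Q$, the cone $\mathcal C$ is unchanged when the action is conjugated by a homeomorphism of the plane.

Choose a line of rational slope through $p$ which misses $\rho(F)$. It has an equation $\chi(z,1)=0$, where $\chi$ is a linear form mapping $\Z^3$ onto $\Z$. Take a basis $e_1,e_2,e_3$ of $\Z^3$ with $\chi(e_1)=\chi(e_2)=0$ and $\chi(e_3)=1$. As $\mathcal C\cap\ker\chi=\{0\}$, each $R(Q)\cap\ker\chi$ is finite. So $\Z e_1+\Z e_2$ acts properly discontinuously, and freely since it has no torsion. The quotient is a surface with fundamental group $\Z^2$, hence a torus.

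After a conjugacy, then, $e_1$ and $e_2$ act as the translations by $(-1,0)$ and $(0,-1)$, and $e_3$ acts as a lift $F'$ of a torus homeomorphism homotopic to the identity. In the new basis $\rho(F')\times\{1\}=\mathcal C\cap\{\chi=1\}$. Thus $\rho(F')$ is the image of $\rho(F)$ under a projective map in $\mathrm{PGL}(3,\Z)$ which sends $p$ to infinity. The image of $I$ is an edge of rational slope without rational points, which we have already excluded.
\end{proof}

\subsection{An example: an edge without rational points}\label{sec:example}

We first construct a diffeomorphism whose rotation set is a segment, by successive perturbations of reparametrized flows. This step is in the spirit of Avila's example, but we need an additional monotonicity property. We then blow up the orbit of a curve, in the manner of Denjoy, and insert a fixed point.

Call $F$ \emph{integrable} if there is a $C^\infty$ diffeomorphism $H$ of $\R^2$, commuting with $\Z^2$, such that
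\[
HFH^{-1}(z)=z+r+\tau(z)w,
\]
where $r,w\in\Q^2$, $w\ne0$, and:
\begin{itemize}
\item $\tau$ is smooth, nonconstant, and invariant under translation by $\Z^2+\Z r+\R w$;
\item the nonzero tangent vectors $(x,y)$ to the \emph{leaves} $H^{-1}(z+\R w)$ satisfy $|x|<|y|$.
\end{itemize}
In this case $\rho(F)$ is the segment $r+\tau(\R^2)w$, which is not horizontal.

Let $\Delta=\{(x,y):-1\le x\le-|y|\}$. A \emph{drifting orbit} is a sequence with $z_{k+1}\in F(z_k+\Delta)$. For integrable $F$, let $\ell$ be the linear form with $\ell(w)=0$ and $\ell(1,0)=1$, and put $\lambda=\ell\circ H$. Then $\lambda-\ell$ is bounded and $\lambda\circ F=\lambda+\ell(r)$. By the condition on the leaves, $\lambda$ decreases in all the directions of $\Delta$. Therefore every drifting orbit satisfies
\begin{equation}\label{eq:drift}
\ell(z_k-z_0)\le k\ell(r)+2\|\lambda-\ell\|_\infty.
\end{equation}

\begin{lemma}\label{lem:step}
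Let $F$ be integrable and $p\in\Q^2$. There are integrable maps $F'$ arbitrarily $C^\infty$-close to $F$, with $\rho(F')$ arbitrarily close to $\rho(F)$, such that the line containing $\rho(F')$ avoids $p$.
\end{lemma}
\begin{proof}
We work in the coordinate $H$. Adding a small constant to $\tau$, we may assume that the endpoint $r+(\min\tau)w$ is rational and different from $p$. We rename it $r$, so that $\min\tau=0$. The map is then the translation by $r$ composed with the time-one map of the vector field $X=\tau w$, which is periodic under the lattice $\Gamma=\Z^2+\Z r$. Choose linear coordinates $(u,v)$ in which $\Gamma=\Z^2$ and, after rescaling $\tau$ and $w$, $X=\tau(u)\partial_v$. Let $\tau(u_0)=0$ and $\tau(u_1)=\max\tau=b$. For small $\delta,\eps,\kappa>0$, to be chosen in this order, put $X'=\tau'Y$, where
\begin{align*}
\tau'&=\tau(u)+\delta\bigl(\sin^2\pi(u-u_0)+\sin^2\pi v\bigr)+\kappa,\\
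Y&=\partial_v+\delta\bigl(\sin^2\pi(u-u_1)+\eps\bigr)\partial_u.
\end{align*}
Let $F'$ be the translation by $r$ composed with the time-one map of $X'$.

Along the flow of $Y$, the coordinate $u$ increases by $1$ in a time $N$ which depends continuously on $\eps$ and tends to infinity as $\eps\to0$. We take $\eps$ such that $N$ is a large integer. In $\R^2/\Gamma$ all orbits are then closed, have class $(1,N)$, and cross the circle $u=u_0$ exactly once. The orbit through $(u_0,s)$ has period $P(s)=\int_0^Ndt/\tau'$ for $X'$, the integral being taken along the flow of $Y$.

For every $s$ we have $N/P(s)\le b+2\delta+\kappa$. The orbit through $(u_0,1/2)$ stays away from $(u_0,0)$, and it spends a bounded time outside any given neighborhood of the circle $u=u_1$, both uniformly in $\eps$ and $\kappa$. So $N/P(1/2)\ge b-\delta$ for small $\eps$. Once $\eps$ is fixed, $P(0)\to\infty$ as $\kappa\to0$. Thus the segment $\{(1,N)/P(s):s\in\R\}$ is as close as we wish to $\{0\}\times[0,b]$.

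The map sending $(t,s+Nt)$ to the image of $(u_0,s)$ under the flow of $X'$ at time $tP(s)$ is a diffeomorphism commuting with $\Gamma$. It conjugates the field $(1,N)/P(v-Nu)$ to $X'$. The new leaves are the orbits of $Y$, whose directions are close to the old ones. So $F'$ is integrable, and $\rho(F')$ is the above segment translated by $r$. Its line $r+\R(1,N)$ contains $p$ for at most one $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:example}]
Enumerate $\Q^2=\{p_1,p_2,\dots\}$. Starting from $F_0(x,y)=(x,y+\sin2\pi x)$, apply Lemma \ref{lem:step} repeatedly to obtain integrable maps $F_n$ whose lines $L_n$ avoid $p_n$. Let $W_n$ be the closed half-plane to the left of $L_n$. By \eqref{eq:drift} there is $k_n$ such that $(z_{k_n}-z_0)/k_n$ is at distance less than $1/n$ from $W_n$ for every drifting orbit of $F_n$, and from $\rho(F_n)$ for every true orbit. These conditions are $C^0$-open.

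If each perturbation is small enough, $F_n$ converges to a lift $F$ of a $C^\infty$ diffeomorphism $f$ satisfying all these conditions, and $\rho(F_n)$ converges to a segment $I$ of vertical extent greater than $1$ whose line $L$ avoids every $p_n$. Let $W$ be the closed half-plane to the left of $L$. Cutting long orbits into blocks of length $k_n$, we see that $\rho(F)\subset I$, and that all limits of average displacements along drifting orbits of $F$ belong to $W$. Upper semicontinuity of the rotation set \cite{mz} gives $\rho(F)=I$. In particular $f$ has no periodic points.

Let $\sigma\subset\T^2$ be the graph of a smooth function $\psi\colon\T\to\R$ with $|\psi'|<1$. As $f$ has no periodic points, the multijet transversality theorem \cite[Chapter II, \S4]{gg} lets us choose $\psi$ so that the curves $f^n(\sigma)$, $n\in\Z$, are pairwise transverse and no three of them meet. Thus each orbit visits $\sigma$ at most twice. Also $f(\sigma)$ meets $\sigma$, since otherwise $I$ would have vertical extent at most $1$.

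Define $s\colon\T^2\to\T$ by $s(x,y)=y-\psi(x)$. Let $c\colon\T\to\T$ be a monotone map of degree one which collapses a closed interval $J$ to $0$ and is injective elsewhere. Consider
\[
\Sigma=\{(z,(\theta_n))\in\T^2\times\T^{\Z}:c(\theta_n)=s(f^n(z))\text{ for all }n\},
\]
with its projection $\pi\colon\Sigma\to\T^2$ and the homeomorphism $\hat f(z,(\theta_n))=(f(z),(\theta_{n+1}))$.

The space $\Sigma$ is the inverse limit of the spaces $\Sigma_k$ defined by the indices $|n|\le k$. At any point of $\T^2$ at most two of the functions $s\circ f^n$ vanish, and they are part of a local coordinate system. Hence each $\Sigma_k$ is a closed surface. The fibers of $\Sigma_{k+1}\to\Sigma_k$, of $\Sigma_0\to\T^2$ and of $\pi$ are points, arcs or squares. A map between closed surfaces with such fibers is a uniform limit of homeomorphisms \cite[\S25]{daverman}. An inverse limit of compact metric spaces whose bonding maps are uniform limits of homeomorphisms is homeomorphic to these spaces \cite{brown}. So $\Sigma$ is a torus, and we may identify it with $\T^2$ in such a way that $\pi$, and therefore $\hat f$, is homotopic to the identity.

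We have $\pi^{-1}(\sigma)=S\times J$, where the second factor is the coordinate $\theta_0$, and $S$ is the circle obtained from $\sigma$ by replacing with an arc each of its intersection points with the other curves. Parametrize $S$ by $\R/\Z$. Given a continuous $a\colon J\to[0,1]$ vanishing at the endpoints, let $\phi$ be the homeomorphism of $\Sigma$ which rotates each circle $S\times\{\theta\}$ to the left by $a(\theta)$ and is the identity elsewhere. Let $\theta^*$ be the midpoint of $J$. Choose $z\in\sigma\cap f^{-1}(\sigma)$, and let $\hat z$ be the point above $z$ with $\theta_0=\theta_1=\theta^*$. Both $\hat z$ and $\hat f(\hat z)$ lie on $S\times\{\theta^*\}$, so we can choose $a$ such that $\phi(\hat f(\hat z))=\hat z$. Then $g=\hat f\circ\phi$ is homotopic to the identity and has a fixed point.

A lift of $\pi$ is at bounded distance from the identity. Since $|\psi'|<1$, it sends the orbits of a suitable lift $G$ of $g$ to drifting orbits of $F$, which are true orbits as long as they avoid the lifts of $\sigma$. Hence $\rho(G)\subset W$. Each endpoint of $I$ is the rotation vector of an orbit of $f$, and this orbit eventually avoids $\sigma$. So $I\subset\rho(G)$. Finally, the fixed point gives an integer vector in $\rho(G)$, which cannot belong to $L$. Thus $\rho(G)$ has nonempty interior, and $\rho(G)\cap L$ is an edge without rational points.
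\end{proof}

\end{document}
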